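\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\kb}{{\mathcal B}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\km}{{\mathcal M}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Chow}{Chow}
\newtheorem{sub}{}[section]

\begin{document}

\title[Bubble models]{Bubble models of vector bundles in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an algebraic model for the bubbling of vector bundles on complex
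manifolds of any dimension. To a flat family of torsion free sheaves we attach a
canonical modification of its total space, on which the locally free part of the
family extends to a vector bundle with an orbifold structure. The extension commutes
with base change, duals and tensor products. It determines the Hermitian--Einstein
metrics of a reflexive sheaf, or of a family of bundles with stable limits, uniformly
near their singularities and up to arbitrarily small powers of a boundary equation.
For coprime rank and degree we obtain a projective bubble compactification of the
moduli space of stable bundles. Some examples on threefolds are computed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the degeneration of vector bundles on a complex
manifold of arbitrary dimension. We show that a flat family of torsion free sheaves can
be replaced, canonically and in finitely many steps, by a vector bundle with an orbifold
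structure on a modification of the total space, and that this bundle describes the
singularities of Hermitian--Einstein metrics. We deduce a compactification of moduli
spaces of stable bundles, and we end with some explicit examples.

On a surface, a sequence of anti-self-dual connections degenerates at finitely many
points, and repeated rescaling produces a finite tree of instantons, see \cite{Fe}.
Markushevich, Tikhomirov and Trautmann \cite{MTT} proposed an algebraic version of this
process in rank 2. They replace singular sheaves by bundles on trees of surfaces, and
base their construction on a completeness and a separatedness theorem for one-parameter
families. They note that their limits need not be trivial on the double lines, which
prevents a comparison with connections, and that they have no morphism to the
Gieseker--Maruyama space. One would like an algebraic limit which is canonical and which
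is the limit seen by the connections.

In dimension $n\ge3$ there is no finite tree. Curvature concentrates along subvarieties
\cite{Ti}, the limit has essential singularities, and the bubbles may be singular along
subvarieties which reach infinity. Even the Hermitian--Einstein metric of Bando and Siu
\cite{BS} on a single reflexive sheaf has been described only one point at a time.
Chen and Sun \cite{CS1,CS2,CS3} determined its tangent cone at a point and the growth of
sections on small balls around that point. These data jump from point to point. They do
not give the metric along a curve tangent to the singular set or to the bubbling locus
of the tangent cone.

Our main result is that all points and all scales are governed by one finite object.
Let $\kf$ be a flat family of torsion free sheaves on $X$ with a normal base $S$, which
may be a point. Let $E$ be its restriction to the open set $U\subset X\times S$ where it
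is locally free. Theorem \ref{thmmodel} provides a canonical modification
\[
\sigma: Y\to X\times S,
\]
projective over relatively compact sets, an effective $\Q$-Cartier divisor $D$ with
$Y\smallsetminus D=U$, and an extension $\widehat E$ of $E$ to $Y$ as an orbibundle. We
call $(Y,D,\widehat E)$ the {\em bubble model}. It commutes with base change, and
$\widehat E$ depends only on $E$ and is compatible with homomorphisms, duals and tensor
products.

Theorem \ref{thmmetric} compares the model with the metrics. Let $H$ be an admissible
Hermitian--Einstein metric on a reflexive sheaf, or the family of normalized
Hermitian--Einstein metrics of stable bundles which degenerate to stable sheaves. If
$\rho$ is a local equation of $D$, then in a local frame of $\widehat E$
\[
C_\eps^{-1}|\rho|^{\eps}\le H\le C_\eps|\rho|^{-\eps},\qquad
|F_H|\le C_\eps|\rho|^{-2-\eps}\qquad\text{for every }\eps>0 .
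\]
Thus $\widehat E$ is the prolongation of $E$ by growth order, in the sense used by
Simpson and Mochizuki for harmonic bundles \cite{Si,Mo}, and this prolongation is locally
free. To our knowledge both theorems are new already for one reflexive sheaf on a
threefold. For coprime rank and degree they lead to a projective compactification which
dominates that of Gieseker--Maruyama (Theorem \ref{thmcomp}).

The construction is made with a moving base point. Near the point we take a free
resolution adapted to the tangent cone, remove as many terms of negative weight as
possible, and rescale until the remaining ones have size one. This produces a bubble on
$\C^n$, attached along a sheaf on $\P_{n-1}$ which is semistable of parabolic degree
zero. For $n=2$ this says that the sheaf is trivial on the double line. The main
algebraic step is a monotonicity theorem, by which the process stops. The main analytic
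step is an estimate across a neck, which makes no assumption on the singularities of the
cone.

Our results have the following limits. The boundary objects of the compactification are
defined as limits. We give neither an intrinsic list of them nor a deformation theory.
Further, for a family with strictly semistable limits the bubble model exists, but
Theorem \ref{thmmetric} applies only if the local sections of the family stay bounded.
Finally, the loss of $\eps$ cannot be avoided, see \ref{ex3}.

We mention some related work. The existence of algebraic tangent cones is due to Chen and
Sun \cite{CS2}. Comparison with approximately Hermitian--Einstein cone metrics was used
for homogeneous singularities in \cite{CS1}; see also \cite{JSW}. The idea of obtaining
bubbles as negative weight deformations of a cone comes from the work of Sun,
de Borbon--Spotti and Odaka on K\"ahler--Einstein metrics \cite{Su,dBS,Od}. Chen studied
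algebraic bubbles of rank 2 on surfaces \cite{C1} and at isolated points of threefolds
\cite{C2}, and Li \cite{Li} constructed a basic analytic example on $\C^3$. Uhlenbeck
limits are compared with flat limits in \cite{GSTW} and \cite{Zh}. Timofeeva \cite{Tim}
replaces sheaves by bundles in any dimension by a different procedure, based on blowing
up a free resolution. Note that the most obvious such replacement, $\sigma^*\kf$ modulo
torsion, changes the determinant and does not commute with duals.

Throughout, $X$ is a complex manifold of dimension $n\ge2$, the rank is $r$, and
``semistable'' and ``stable'' refer to the slope. We work with complex spaces. When $X$
and $S$ are projective, $Y$ is a projective variety.

\section{Cones}

\begin{sub}\label{weights}{\bf Weights.}\rm\
Put $R=\C[z_1,\dots,z_n]$ and $\ko=\C\{z_1,\dots,z_n\}$. The letter $P$ denotes a finite
sequence $P_0,P_1,\dots$ of free modules with finite bases, each basis element $e$ having
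a degree $\lambda(e)\in\Q$. We keep this letter after an extension of scalars. The
element $z^\alpha e$ has degree $|\alpha|+\lambda(e)$, and the monomial map
$e\mapsto z^\alpha e'$ has {\em weight} $|\alpha|+\lambda(e')-\lambda(e)$. Every map
$\phi$ between such modules is the sum of its components $\phi_w$ of weight $w$. Only
finitely many monomial maps have negative weight.

Let $G$ be a finitely generated $\Q$-graded $R$-module and $(P,d_0)$ a graded free
resolution. Define $\deg G$ and $\Theta(G)$ by
\begin{equation}\label{ch}
\ch G=\sum_i(-1)^i\sum_{e\in P_i}\exp(-\lambda(e)x)
=\rk G+(\deg G)\,x-\Theta(G)\,x^2+\cdots,
\end{equation}
where $e$ runs over the basis. This series depends only on the Hilbert function, because
$\sum_\lambda\dim G_\lambda\exp(-\lambda x)=\ch G/(1-\exp(-x))^n$.
For $0\le a<1$, the summand $\bigoplus_{k\in\Z}G_{a+k}$, with $G_{a+k}$ placed in degree
$k$, defines a sheaf $F_a$ on $\P_{n-1}$.
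\end{sub}

\begin{sub}\label{defcone}{\bf Definition.}\rm\
A torsion free graded module $G$ is a {\em cone} if $\deg G=0$ and $\deg G'\le0$ for all
graded submodules $G'$. Equivalently, every nonzero $F_a$ is semistable of slope $a$.

The degrees occurring in a cone of rank $r$ lie in $\frac1N\Z$, where $N=r!$. We only use
resolutions with degrees in this group.
\end{sub}

\begin{sub}\label{lemcone}{\bf Lemma.}
\begin{itemize}
\item[(i)] If $G_1,G_2,G_3$ are cones, every bilinear map $G_1\times G_2\to G_3$ of
negative degree is zero. In particular there are no homomorphisms of negative degree
between cones, and a cone has no elements of negative degree.
\item[(ii)] Cones remain cones when a variable is adjoined to an integrally graded cone,
and under the substitution $z_j\mapsto z_j^N$, which multiplies all $\lambda(e)$ by $N$.
Every cone has $\Theta\ge0$.
\item[(iii)] Among the differentials of weight $0$ on a given $P$, those which resolve a
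cone form an open set.
\end{itemize}
\end{sub}

\begin{proof}
(i) The module $(G_1\otimes G_2)^{**}$ is a cone, since tensor products of semistable
sheaves are semistable modulo torsion \cite[Theorem 3.1.4]{HL}. A nonzero image of
$G_1\otimes G_2$ under a map of negative degree would be a submodule of $G_3$ of positive
degree. For the last assertions take $G_2=R$, or $G_1=G_2=R$.

(ii) Semistability is preserved by finite pullback, and a sheaf is semistable if its
restriction to a hyperplane is torsion free and semistable. The substitution makes the
grading integral and multiplies $\Theta$ by $N^2$. Adjoining a variable does not change
$\Theta$. After both operations, $\Theta$ is the second Chern class of a semistable sheaf
with $c_1=0$, and Bogomolov's inequality applies.

(iii) By \cite{BE}, the complex resolves a torsion free module if and only if the minors
of the expected size of the $i$-th map vanish in codimension at least $i+1$, for all $i$.
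These loci are homogeneous, so the condition is open. Where it holds the cokernels form a
flat family, and semistability is open in flat families.
\end{proof}

\begin{sub}\label{types}{\bf Types.}\rm\
The {\em type} of a cone is the function
$\nu(\lambda)=\sum_{\mu\le\lambda}\dim G_\mu$. It determines $\Theta$. For types of cones
of rank $r$ we write $\nu'\prec\nu$ if
\[
\Theta(\nu')<\Theta(\nu),\qquad\text{or}\qquad
\Theta(\nu')=\Theta(\nu),\quad \nu'\ge\nu,\quad \nu'\ne\nu .
\]
This is a partial order, in which the smaller types are the less singular ones.
\end{sub}

\begin{sub}\label{dcc}{\bf Lemma.}
There is no infinite sequence $\nu_1\succ\nu_2\succ\cdots$.
\end{sub}

\begin{proof}
Suppose that the cones $G_i$ have such types. As $\Theta\in\frac1{2N^2}\Z_{\ge0}$, we may
assume that $\Theta$ is constant, so that the functions $\nu_i$ increase. We have
$\Theta(G_i^{**})\le\Theta(G_i)$, and each summand of $G_i^{**}$ has $\Theta\ge0$. Hence
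the reflexive semistable sheaves $F_a^{**}$ have bounded rank, slope and discriminant. By
Maruyama's theorem (\cite{Ma}, \cite[Theorem 4.4]{La}) such sheaves form a bounded family.
For $n=2$ they are trivial. Passing to a subsequence, we may therefore assume that the
$G_i^{**}$ have the same Hilbert function and are quotients of one graded free module
$P_0$.

Write $G_i^{**}/G_i=P_0/I_i$, and let $J_i$ be the initial submodule of $I_i$ for a fixed
monomial order. Antichains of monomial ideals are finite \cite{Mac}, and $R$ is
noetherian. So every sequence of monomial ideals has a weakly decreasing subsequence.
Applying this to each component of $P_0$, we find $i<j$ with $J_i\supset J_j$. Then
$\nu_i\ge\nu_j$, a contradiction.
\end{proof}

\begin{sub}\label{standard}{\bf Standard resolutions.}\rm\
Let $M$ be a finitely generated torsion free $\ko$-module. A free resolution $(P,d)$ of
$M$ is {\em standard} if $d$ has no terms of negative weight and $(P,d_0)$ resolves a cone
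$G$. Let $F^\lambda M$ be the image of the part of $P_0$ of degree $\ge\lambda$. Since
$d_0$ is exact, $\gr M=G$. Conversely, if $M$ has a good filtration with $\gr M=G$, every
graded resolution of $G$ lifts to a filtered resolution of $M$.
\end{sub}

\begin{sub}\label{tangent}{\bf Proposition}\ {\rm (Chen--Sun)}.
Every $M$ has a standard resolution. The filtration, and hence the cone $G$, do not
depend on it. The module $M$ is free if and only if $G$ has the type of $R^r$.
\end{sub}

We call $G$ the {\em tangent cone} of $M$, and its type the type of $M$.

\begin{proof}
Let $D_0=\P_{n-1}$ be the exceptional divisor of the blowup of the origin. The existence
theorem of \cite{CS2} says that $M^{**}$ extends from the punctured ball to a reflexive
sheaf $\widetilde M$ on the blowup, such that the Harder--Narasimhan slopes of
$\widetilde M|D_0$ satisfy $\mu_1>\dots>\mu_k>\mu_1-1$. Let
$\widetilde M_i\subset\widetilde M$ be the preimage of the $i$-th step of this filtration,
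and let $Q_i$ be its $i$-th quotient. The direct images of the sheaves
$\widetilde M_i(-lD_0)$, indexed by $\mu_i+l$, form a good filtration of $M^{**}$. Its
graded piece of degree $\mu_i+l$ is contained in $H^0(Q_i(l))$, with equality for large
$l$ by Serre vanishing. So $\gr M^{**}$ is a cone. For the induced filtration, $\gr M$
agrees with $\gr M^{**}$ outside codimension 2, and is a cone as well.

Given two standard filtrations, let $w$ be maximal with
$F^\lambda\subset F'^{\lambda+w}$ for all $\lambda$. The identity induces a nonzero map
of degree $w$ between the cones, so $w\ge0$. By symmetry $F=F'$.

In particular a free module has the tangent cone $R^r$. Conversely, let $G$ have the type
of $R^r$. Choose a maximal $R$-independent subset of its part of degree 0. It generates a
free submodule of degree 0. By semistability this submodule is saturated in codimension 1,
hence saturated, and so it contains all elements of degree 0. Its rank is therefore $r$,
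and it equals $G$ by comparison of Hilbert functions. Then $M$ has $r$ generators and is
free.
\end{proof}

\section{Bubbles}

\begin{sub}\label{defbubble}{\bf Definition.}\rm\
Let $(P,d_0)$ resolve a cone $G$. A {\em bubble} on $G$ is a differential $d=d_0+d_-$ on
$P$, where $d_-$ has only terms of negative weight. It is {\em trivial} if
$d=gd_0g^{-1}$ for an automorphism $g$ such that $g-1$ has only terms of negative weight.

Since $d_0$ is exact, $(P,d)$ resolves an $R$-module $B$. Let $B_{\le\lambda}$ be the
image of the part of $P_0$ of degree $\le\lambda$. The resolution is strictly compatible
with these increasing filtrations, and the graded module of $B$ is $G$. In particular $B$
is torsion free. It is a sheaf on $\C^n$ with the cone $G$ at infinity.
\end{sub}

\begin{sub}\label{mono}{\bf Monotonicity Theorem.}
For a nontrivial bubble on a cone of type $\nu$, the type $\nu'$ of $B\otimes\ko$
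satisfies $\nu'\prec\nu$.
\end{sub}

\begin{proof}
Let $(P',d')$ be a standard resolution of $B\otimes\ko$, with cone $G'$, and let
$F^\lambda$ be the induced filtration of $B$. Then
\[
\nu(\lambda)=\dim B_{\le\lambda},\qquad \nu'(\lambda)=\dim B/F^{>\lambda}.
\]

{\bf Step 1}: Suppose that $B_{\le\lambda}\cap F^{>\lambda}=0$ for all $\lambda$. Then
$\nu'\ge\nu$. For $x>0$,
\[
0\le\sum_{\lambda\in\frac1N\Z}(\nu'(\lambda)-\nu(\lambda))\exp(-\lambda x)
=\frac{\ch G'-\ch G}{(1-\exp(-x))^n(1-\exp(-x/N))}.
\]
The numerator begins with $(\Theta(G)-\Theta(G'))x^2$, so $\Theta(G')\le\Theta(G)$.

It remains to exclude $\nu'=\nu$. In that case $B=B_{<\lambda}\oplus F^{\lambda}$ for all
$\lambda$, and $B_{\le\lambda}\cap F^\lambda$ maps isomorphically onto $G_\lambda$. The
inverse maps form an $R$-linear filtered isomorphism $G\to B$ which induces the identity
on the graded modules. By strictness it lifts, one term of the resolution at a time, to a
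map of complexes $g:(P,d_0)\to(P,d)$ such that $g-1$ lowers degrees. So the bubble is
trivial.

{\bf Step 2}: Otherwise there is $0\ne s\in B_{\le\lambda}\cap F^\mu$ with $\mu>\lambda$.
We will show that $\Theta(G')<\Theta(G)$. Applying the operations of
Lemma \ref{lemcone}(ii) to both resolutions, we may assume that all degrees are integers
and that $n\ge3$.

Let $Q$ be the blowup of $\P_n$ at the origin. It is a $\P_1$-bundle
$\pi:Q\to\P_{n-1}$ with two disjoint sections, the exceptional divisor $D_0$ and the
hyperplane at infinity $D_\infty$. The pullback of the hyperplane class of $\P_{n-1}$ is
$h=D_\infty-D_0$. Extend $B$ from $\C^n\smallsetminus0$ to a sheaf $\kb$ on $Q$ as
follows. Near $D_\infty$ take the cokernel of $d$ on the bundles
$\bigoplus\ko_Q(-\lambda(e)D_\infty)$. Near $D_0$ take the cokernel of $d'$ on the bundles
$\bigoplus\ko_Q(\lambda(e')D_0)$. On the two divisors these complexes restrict to
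resolutions of the sheaves of $G$ and $G'$. Hence $\kb$ is torsion free, $c_1(\kb)=0$, and
\begin{equation}\label{ch2}
\ch_2(\kb)\,h^{n-2}=\ch_2(\kb)\,h^{n-3}(D_\infty-D_0)=\Theta(G')-\Theta(G).
\end{equation}
The element $s$ gives a nonzero map $\ko_Q(\mu D_0-\lambda D_\infty)\to\kb$. Its source
has degree $\mu-\lambda>0$ on the fibres of $\pi$.

{\bf Step 3}: Let $C\subset\P_{n-1}$ be a general complete intersection curve of high
degree, and put $\Sigma=\pi^{-1}(C)$ and $C_\infty=\Sigma\cap D_\infty$. Let $f$ be the
class of a fibre. The sheaf $\kb_\Sigma$ is torsion free, and locally free along
$C_\infty$. By the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL} it is semistable on
$C_\infty$. So $c_1(F)\cdot C_\infty\le0$ for all saturated $F\subset\kb_\Sigma$.

By Step 2 there are saturated $F$ with $c_1(F)\cdot f>0$. These fibre degrees are bounded,
so the ratios $-(c_1(F)\cdot C_\infty)/(c_1(F)\cdot f)$ attain a minimum $t\ge0$, at some
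$F$. The class $A=C_\infty+tf$ is nef and $A^2>0$. All subsheaves of $\kb_\Sigma$ have
$A$-degree $\le0$, and $\xi=c_1(F)$ has $\xi\cdot A=0$. Thus $F$ and $\kb_\Sigma/F$ are
$A$-semistable. Since $\xi\cdot f>0$, the Hodge index theorem gives $\xi^2<0$.
Bogomolov's inequality holds for semistability with respect to a nef class of positive
square \cite[Theorem 7.3.3]{HL}. Therefore
\[
\ch_2(\kb_\Sigma)\le\frac{\xi^2}{2\rk F}+\frac{\xi^2}{2(r-\rk F)}<0,
\]
and (\ref{ch2}) finishes the proof.
\end{proof}

\section{Chains of bubbles}

\begin{sub}\label{germs}{\bf Families of germs.}\rm\
Let $T$ be a normal complex space. A {\em family of germs} over $T$ is a coherent sheaf
$M$ of rank $r$ on a neighbourhood of $T\times0$ in $T\times\C^n$, flat over $T$, whose
fibres $M(y)$, $y\in T$, are torsion free $\ko$-modules. We assume that $M(y)$ is free on
the complement $T^\circ$ of a nowhere dense analytic subset.

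We use two standard consequences of flatness. A free resolution of $M(y)$ lifts to one of
$M$ near $y$. A finite complex of free modules which is a resolution on one fibre is a
resolution of a flat module nearby.
\end{sub}

\begin{sub}\label{neck}{\bf Definition}\rm\ (Necks and chains).
A {\em neck} of $M$ consists of a free resolution $(P,d)$ of $M$ and a holomorphic
function $\tau$ on $T$, called its {\em scale}, with a given $N$-th root and with nowhere
dense zero set, such that
\begin{itemize}
\item[(i)] the differential $d^\tau=\sum_w\tau^wd_w$ is holomorphic;
\item[(ii)] at each zero $y$ of $\tau$, the differential $d_0(y)$ resolves a cone.
\end{itemize}
At a zero of $\tau$, $d(y)$ is a standard resolution of $M(y)$ and $d^\tau(y)$ is a bubble
on its tangent cone. The neck is {\em stable} if all these bubbles are nontrivial.

The module $M'$ resolved by $d^\tau$ is again a family of germs. Where $\tau\ne0$, it is
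the pullback of $M$ under $z\mapsto\tau z$, with the generators $\tau^{-\lambda(e)}e$.
A cone has degree 0, so by (\ref{ch}) these powers of $\tau$ cancel in the determinant of
the complex. Thus
\begin{equation}\label{det}
\det M'\ \text{is the pullback of}\ \det M,\ \text{also along}\ \tau=0 .
\end{equation}

A {\em chain} is a sequence of necks leading from $M=M^{(0)}$ through
$M^{(1)},M^{(2)},\dots$ to a family $M^{(m)}$ of free modules. Its {\em lattice} is the
vector bundle $M^{(m)}|_{z=0}$ on $T$. Away from the zeros of the scales it coincides
with $M|_{z=0}$.

These notions do not depend on coordinates. Indeed, a change of coordinates $\psi(y,z)$
which fixes $z=0$ becomes after a neck the change of coordinates
$\tau^{-1}\psi(y,\tau z)$, and this is linear where $\tau=0$. Multiplying $\tau$ by a unit
also amounts to a change of coordinates.
\end{sub}

\begin{sub}\label{first}{\bf Proposition}\ {\rm (The first scale)}.
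Let $M(y_0)$ have type $\nu$. Near $y_0$ there are a resolution $(P,d)$ of $M$, finitely
many holomorphic functions $c_j$ vanishing at $y_0$, and numbers $w_j\in\frac1N\Z_{>0}$
with the following properties.
\begin{itemize}
\item[(i)] At the common zeros of the $c_j$ the type is $\nu$.
\item[(ii)] Suppose that after a base change $c_j=\tau^{w_j}b_j$, where $\tau$ is as in
\ref{neck} and the $b_j$ are holomorphic without common zeros. Then $(P,d,\tau)$ is a
stable neck.
\end{itemize}
\end{sub}

\begin{proof}
Lift a standard resolution of $M(y_0)$ to a resolution $(P,d)$ of $M$. Let $\fg^i$ be the
finite dimensional space spanned by the monomial maps $P_\bullet\to P_{\bullet-i}$ of
negative weight. Choose a decomposition into graded subspaces
\[
\fg^1=[d_0(y_0),\fg^0]\oplus V .
\]
Let $p$ be the operation of taking the terms of negative weight and projecting to the
first summand. Consider the equation
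\[
p\big((1+\xi)\,d(y)\,(1+\xi)^{-1}\big)=0,\qquad \xi\in\fg^0 .
\]
It is polynomial in $\xi$ and in finitely many Taylor coefficients of $d(y)$, and it holds
for $y=y_0$, $\xi=0$. Its linearization there is $\xi\mapsto[\xi,d_0(y_0)]$ plus a map
which raises weights, and so it is surjective. By the implicit function theorem there is a
holomorphic solution $\xi(y)$ with $\xi(y_0)=0$. After this conjugation the negative part
of $d$ is $\sum c_jv_j$, where $v_j$ is a homogeneous basis of $V$. Let $-w_j$ be the
weight of $v_j$.

At a common zero $y$ of the $c_j$ we have $d_0(y)^2=0$. For $y$ near $y_0$,
Lemma \ref{lemcone}(iii) shows that $d_0(y)$ resolves a cone $G_y$, which has type $\nu$.
This proves (i).

For such $y$ the complex $(\fg^\bullet,[d_0(y),\cdot])$ computes the part of
$\Ext^\bullet_R(G_y,G_y)$ of negative degree. By Lemma \ref{lemcone}(i) it is exact at
$\fg^i$ for $i\le0$. Hence the dimension of $[d_0(y),\fg^0]$ does not depend on $y$, and
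this space is still complementary to $V$ for $y$ near $y_0$.

In the situation of (ii), the bubble at a zero of $\tau$ is $d_0(y)+v$ with
$v=\sum b_jv_j\ne0$. Suppose that it equals $gd_0(y)g^{-1}$. Let $\xi$ be the nonzero
component of $g-1$ whose weight is nearest to 0, and choose $g$ so that this weight is as
negative as possible. Then $[\xi,d_0(y)]\ne0$, for otherwise we could replace $g$ by
$g(1+\xi)^{-1}$. So $[\xi,d_0(y)]$ is a nonzero component of $v$ and lies in $V$, which is
impossible.
\end{proof}

For the rest of this section $T=(\C,0)$, with coordinate $t$, and $T^\circ$ is the
punctured germ. We freely adjoin roots of $t$. The {\em length} of a neck is
$\ord_t\tau\in\Q$. We omit necks of length 0 and take $\tau$ to be a power of $t$.

\begin{sub}\label{compl}{\bf Completeness Theorem.}
After a finite base change, every family of germs over $(\C,0)$ has a chain of stable
necks. The types of the special fibres of $M^{(0)},M^{(1)},\dots$ are strictly decreasing.
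\end{sub}

\begin{proof}
If $M(0)$ is not free, the functions $c_j$ of Proposition \ref{first} are not all zero,
by part (i) of that proposition and Proposition \ref{tangent}. Then $\tau=t^\ell$ with
$\ell=\min_j(\ord c_j)/w_j$ defines a stable neck. The type drops by Theorem \ref{mono},
and the process stops by Lemma \ref{dcc}.
\end{proof}

A neck of length $\ell$ can be {\em subdivided} at any rational $\gamma\in(0,\ell)$, into
the necks $(P,d,t^\gamma)$ and $(P,d^{t^\gamma},t^{\ell-\gamma})$. The special fibre of
$d^{t^\gamma}$ is $d_0(0)$. A free module has necks of any length, with $P=P_0$ in degree
0. Hence finitely many chains can always be subdivided and prolonged so that they have the
same scales, and this does not change their lattices.

\begin{sub}\label{maxpr}{\bf Lemma.}
Let necks of the same length $\ell$ lead from $M_i$ to $M'_i$, $i=1,2,3$. Every bilinear
map $f:M_1\times M_2\to M_3$ induces a bilinear map $M_1'\times M_2'\to M_3'$.
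\end{sub}

\begin{proof}
Lift $f$ to a map $\phi$ between the modules of generators. The rescaled map
$\phi^\gamma=\sum t^{\gamma w}\phi_w$, $\gamma\ge0$, is holomorphic exactly for
\[
\gamma\le\gamma(\phi)=\min_{w<0}\ \ord_t(\phi_w)/|w| .
\]
We have to find a lift with $\gamma(\phi)\ge\ell$. Suppose that there is none. Let
$w(\phi)<0$ be the least weight at which the minimum is attained. Only finitely many
negative weights occur, so the pairs $(\gamma(\phi),w(\phi))$ form a finite set. Choose
$\phi$ for which this pair $(\gamma,w)$ is lexicographically maximal.

The modules obtained from the $M_i$ by rescaling with $t^\gamma$ have no $t$-torsion, so
$\phi^\gamma$ induces a bilinear map between them. As $\gamma<\ell$, their special fibres
are given by standard resolutions, with the original cones $G_i$. The component of lowest
weight of $\phi^\gamma(0)$ has weight $w$ and induces a bilinear map
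$G_1\times G_2\to G_3$ of degree $w$. This map is zero by Lemma \ref{lemcone}(i). So the
component equals $d_0(0)\psi$ for some $\psi$ of weight $w$, where $d$ is the differential
for $M_3$. The number $-\gamma w=\ord_t\phi_w$ is an integer, and
\[
\phi-t^{-\gamma w}d\psi
\]
is another lift of $f$. Its rescaling $\phi^\gamma-d^{t^\gamma}\psi$ is holomorphic, and at
$t=0$ it has no components of weight $\le w$. This contradicts maximality.
\end{proof}

\begin{sub}\label{sep}{\bf Separatedness Theorem.}
For families of germs over $(\C,0)$ the following holds.
\begin{itemize}
\item[(i)] All chains of $M$ have the same lattice $L(M)$, and $\det L(M)=\det M|_{z=0}$.
\item[(ii)] A homomorphism $M_1\otimes M_2\to M_3$ defined outside a subset of codimension
$2$ maps $L(M_1)\otimes L(M_2)$ to $L(M_3)$.
\item[(iii)] The lengths and the modules $M^{(i)}$ of a chain of stable necks are uniquely
determined by $M$.
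\end{itemize}
\end{sub}

\begin{proof}
Bring the chains in question to the same scales and apply Lemma \ref{maxpr} to one neck
after another. This shows that homomorphisms and bilinear maps preserve lattices. For the
identity of $M$ we obtain (i), in view of (\ref{det}).

The module $M_3^{**}$ is also a family of germs, because a reflexive module is torsion
free modulo $t$. The inclusion $L(M_3)\subset L(M_3^{**})$ is an equality, since the
determinants agree. A homomorphism as in (ii) extends to one with values in $M_3^{**}$,
and (ii) follows.

For (iii), suppose that $M$ has two stable necks of lengths $\gamma<\ell$. Subdivide the
longer one at $\gamma$. The special fibre of the intermediate module is the tangent cone
of $M(0)$, and has the same type as $M(0)$. By Lemma \ref{maxpr} this module is the one
produced by the shorter neck, contrary to Theorem \ref{mono}. So the lengths are equal,
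and then so are the resulting modules.
\end{proof}

\section{The bubble model}

\begin{sub}\label{arcs}{\bf Arcs and scales.}\rm\
Let $M$ be a family of germs over $T$. A {\em space over} $T$ is a normal space $T'$ with
a map to $T$ such that the preimage of $T^\circ$ is dense. An {\em arc} in $T'$ is a germ
$a:(\C,0)\to T'$ which lies over $T^\circ$ for $t\ne0$. There is an arc through every
point. By normality, a meromorphic function which is holomorphic over $T^\circ$ is
holomorphic everywhere if it has no pole along any arc.

For an arc $a$ and a type $\nu$, consider the chain of stable necks of $a^*M$. Let
$\gamma_\nu(a)$ be the length of the neck whose cone has type $\nu$, and put
$\gamma_\nu(a)=0$ if there is no such neck. This is well defined by Theorems \ref{compl}
and \ref{sep}. We call $T'$ {\em scaled} if there is a locally finite family of effective
$\Q$-Cartier divisors $D_\nu$ on $T'$, disjoint from the preimage of $T^\circ$, such that
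\[
\gamma_\nu(a)=\ord_t a^*D_\nu\qquad\text{for all arcs $a$ and all $\nu$.}
\]
The $D_\nu$ are then unique. A space over a scaled space is scaled.
\end{sub}

\begin{sub}\label{univ}{\bf Proposition.}
There is a proper map $Y\to T$ from a normal space, which is an isomorphism over
$T^\circ$ and has the following properties.
\begin{itemize}
\item[(i)] $Y$ is scaled, and every scaled space over $T$ maps uniquely to $Y$ over $T$.
\item[(ii)] Over a relatively compact open set, only finitely many $D_\nu$ are nonzero.
There $-\sum m_\nu D_\nu$ is relatively ample, provided each $m_\nu>0$ is large enough in
terms of the $m_{\nu'}$ with $\nu'\prec\nu$.
\item[(iii)] Each point of $Y$ has a neighbourhood with a finite surjective cover $W$,
normal and unramified over $T^\circ$, on which $M$ has a chain. The product of its scales
is an equation of $D=\sum D_\nu$.
\end{itemize}
\end{sub}

We call the spaces $W$ {\em charts}.

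\begin{proof}
By (i), spaces $Y$ constructed over open subsets of $T$ glue. So it suffices to work near
a point $y_0$, and by Lemma \ref{dcc} we may use induction on the type $\nu$ of $M(y_0)$.
We prove at the same time that all types near $y_0$ are $\preceq\nu$. If $M(y_0)$ is free,
take $Y=T$.

{\bf Step 1}: Otherwise take $c_j$ and $w_j$ from Proposition \ref{first}. The $c_j$ have
no common zero in $T^\circ$. Choose an integer $k>0$ with all $k/w_j$ integral, and let
$T_1\to T$ be the normalized blowup of the ideal
\[
J=(c_j^{k/w_j})_j .
\]
On an open set $\Omega\subset T_1$ where $J$ has a generator $f$, let $\Omega'$ be the
normalization of the cover $\theta^{kN}=f$. It is unramified over $T^\circ$, and
$\Omega=\Omega'/\Gamma$ for the cyclic group $\Gamma$ of order $kN$. Put $\tau=\theta^N$.
The functions $b_j=c_j/\tau^{w_j}$ satisfy $b_j^{k/w_j}=c_j^{k/w_j}/f$, so they are
holomorphic and have no common zero. We obtain a stable neck from $M$ to a family $M'$
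over $\Omega'$.

{\bf Step 2}: At the points over $y_0$ we have $\tau=0$, so the type of $M'$ is
$\prec\nu$ by Theorem \ref{mono}. The induction hypothesis applies at these points, with
the preimage of $T^\circ$ as the given open set. The maps $\Omega'\to\Omega$ and
$T_1\to T$ are proper. After shrinking $T$, we may therefore cover $T_1$ by finitely many
$\Omega$ such that the proposition holds for $M'$ on each $\Omega'$, and all types of $M'$
are $\prec\nu$. Outside the zero set of $J$, the fibres of $M$ are fibres of $M'$ up to a
homothety. So their types are $\prec\nu$, while the type on the zero set is $\nu$.

Consider an arc in $\Omega'$. The chain of stable necks of $M$ along it consists of the
neck of Step 1, if its length is positive, followed by the chain of stable necks of $M'$.
Every arc in $T$ lifts to some $\Omega'$ after a base change. It follows that
\begin{equation}\label{gammaJ}
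\gamma_\nu(a)=\tfrac1k\ord_t a^*J
\end{equation}
for all arcs in $T$, and that $M$ and $M'$ have the same $\gamma_{\nu'}$ for
$\nu'\ne\nu$.

{\bf Step 3}: Let $Y'\to\Omega'$ be the space given by the proposition for $M'$. By Step 2
it also has the universal property (i) for $M$ over $\Omega'$. Hence $\Gamma$ acts on
$Y'$ and preserves its divisors. The quotient $Y'/\Gamma\to\Omega$ is proper and is an
isomorphism over $T^\circ$. It is scaled, as one sees by taking norms of local equations.
If $T'$ is a scaled space over $\Omega$, the normalization of $T'\times_\Omega\Omega'$ maps
equivariantly to $Y'$, and so $T'$ maps to $Y'/\Gamma$. Thus the spaces $Y'/\Gamma$ have
the universal property over the sets $\Omega$, and they glue to a space $Y\to T_1$.

Let now $T'$ be any scaled space over $T$. By (\ref{gammaJ}), a power of $J\ko_{T'}$ has,
locally, the same order along all arcs as one function $g$. Dividing its generators by $g$
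gives holomorphic functions without common zeros. So $J\ko_{T'}$ is invertible, and $T'$
maps to $T_1$ and then to $Y$. The map is unique because it is prescribed over $T^\circ$.
This proves (i).

The divisor $-D_\nu$ comes from $T_1$ and is ample over $T$. By induction, a combination
of the other divisors as in (ii) is ample over $T_1$. This gives (ii). For (iii), take a
chart of $Y'$, and put the neck of Step 1 in front of the chain of $M'$.
\end{proof}

\begin{sub}\label{orbi}{\bf Orbibundles.}\rm\
On a chart $W$ the lattice of the chain is a vector bundle $\widehat E_W$, which extends
$M|_{T^\circ\times0}$. Its pullback to any arc $a$ is $L(a^*M)$. On the normalized fibre
product of two charts, the transition matrix between the two bundles is meromorphic, and
by Theorem \ref{sep} it is holomorphic and invertible along all arcs. Hence it is
holomorphic and invertible. Such a compatible system $\widehat E$ of bundles on finite
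local covers is what we call an {\em orbibundle} on $Y$. If $Y$ is replaced by a manifold
on which $D$ has normal crossings, the covers are dominated by Kummer covers, and
$\widehat E$ becomes a parabolic bundle with rational weights.
\end{sub}

\begin{sub}\label{defmodel}{\bf Definition.}\rm\
Let $S$ be a normal space. By a {\em family of sheaves} we mean a coherent sheaf $\kf$ of
rank $r$ on $X\times S$, flat over $S$, with torsion free fibres $\kf_s$. Let $U$ be the
open set where $\kf$ is locally free, and put $E=\kf|U$. The complement of $U$ has
codimension at least 2 in every fibre.

In local coordinates on $X$, the pullback of $\kf$ under $(x,s,z)\mapsto(x+z,s)$ is a
family of germs over an open set $T\subset X\times S$, with $T^\circ=T\cap U$. Its chains
do not depend on the coordinates, by \ref{neck}. So the spaces of Proposition \ref{univ}
and the bundles of \ref{orbi} glue. The resulting triple $(Y,D,\widehat E)$ is the
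{\em bubble model} of $\kf$.
\end{sub}

\begin{sub}\label{thmmodel}{\bf Theorem.}
The bubble model of a family of sheaves has the following properties.
\begin{itemize}
\item[(i)] The space $Y$ is normal, and $\sigma:Y\to X\times S$ is a modification,
projective over relatively compact sets. It maps $Y\smallsetminus D$ isomorphically onto
$U$. The orbibundle $\widehat E$ extends $E$, and $\det\widehat E=\sigma^*\det\kf$.
\item[(ii)] The construction is local on $X\times S$ and commutes with isomorphisms. For a
map $S'\to S$ of normal spaces, the model of the induced family is the normalization of
the closure of $U\times_SS'$ in $Y\times_SS'$, with the pullbacks of $D$ and $\widehat E$.
\item[(iii)] Let $\kf_1,\kf_2,\kf_3$ be families of sheaves on $X\times S$. A homomorphism
$E_1\otimes E_2\to E_3$ over $U_1\cap U_2\cap U_3$ extends to a homomorphism
$\widehat E_1\otimes\widehat E_2\to\widehat E_3$ on any normal modification which dominates
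the three models. Isomorphisms extend to isomorphisms, and perfect pairings to perfect
pairings. In particular $\widehat E$ depends, up to pullback, only on $E$.
\end{itemize}
\end{sub}

\begin{proof}
An arc has a nonempty chain of stable necks exactly if its centre is not in $U$. With
this, (i) follows from Proposition \ref{univ} and (\ref{det}). The numbers $\gamma_\nu(a)$
and the lattice $L(a^*M)$ depend only on $a^*M$. So the space described in (ii) has the
universal property of the model, and the pullbacks of $D$ and $\widehat E$ are the right
ones along all arcs.

A homomorphism as in (iii) is meromorphic, being defined outside codimension 2. For each
arc, it induces a homomorphism of the families of germs outside codimension 2. By
Theorem \ref{sep}(ii) it has no pole along any arc, so it is holomorphic. For an
isomorphism or a perfect pairing, the determinant is a unit outside codimension 2 on
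$X\times S$, and hence everywhere. By (i) it is a unit on the models.
\end{proof}

\begin{sub}{\bf Remark.}\rm\
If $S$ is a point or a smooth curve, every reflexive sheaf on $X\times S$ is a family of
sheaves. We thus obtain an additive tensor functor from reflexive sheaves to orbibundles on
modifications. Every representation of a reductive group is a direct summand of a sum of
tensor products of one faithful representation and its dual. By Tannaka duality, an
algebraic principal bundle with reductive structure group, given outside codimension 2,
therefore extends to a principal bundle on the charts of a single bubble model.
\end{sub}

\section{Hermitian--Einstein metrics}

\begin{sub}\label{notmetric}{\bf Notation.}\rm\
For a K\"ahler form $\omega$ put $\Delta=i\Lambda_\omega\partial\bar\partial$. A metric $H$
on a torsion free sheaf is a smooth Hermitian metric on its locally free part. We write
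$F_H$ for its curvature and $K_H=i\Lambda_\omega F_H$. It is Hermitian--Einstein if $K_H$
is a constant multiple of the identity. We use two classical facts. The curvature of a
quotient metric is bounded below by the curvature of the ambient bundle. If $K_H\le c$ and
$K_h\ge-\varphi$ for two metrics on one bundle, then
\begin{equation}\label{bochner}
\Delta\log\tr(h^{-1}H)\ge-c-\varphi .
\end{equation}
\end{sub}

The next lemma is a variant of the existence of approximate Hermitian--Einstein metrics.
What we need is that the metric is the quotient of a smooth metric on the generators, also
at the singular points of the cone.

\begin{sub}\label{barrier}{\bf Lemma.}
Let $(P,d_0)$ resolve a cone $G$, and let $\eps>0$. There is a smooth metric $k$ on $P_0$
over $\C^n\smallsetminus0$ such that
\[
k(e,e')(\delta z)=\delta^{\lambda(e)+\lambda(e')}k(e,e')(z)\qquad(\delta>0),
\]
and such that its quotient metric $h$ on $G$ satisfies $\int_{1<|z|<2}|K_h|<\eps$ for the
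Euclidean metric.
\end{sub}

\begin{proof}
Put $m=n-1$ and $\omega=i\partial\bar\partial\log|z|^2$ on $\P_m$. Each sheaf $F=F_a$ is a
quotient of the sum of line bundles $P_F$ given by the corresponding part of $P_0$. It
suffices to find a smooth metric on $P_F$ whose quotient metric $h$ has
\begin{equation}\label{L1}
\int_{\P_m}|iF_h\wedge\omega^{m-1}-a\,\omega^m|
\end{equation}
arbitrarily small. Indeed, we then pull it back and multiply it by $|z|^{2a}$, which turns
the curvature into $iF_h-a\omega$. For $m=1$ the sheaf $F$ is trivial and there is nothing
to prove. Let $m\ge2$.

Choose a smooth projective modification $\pi:Q\to\P_m$ such that
$\widetilde F=\pi^*F/\text{torsion}$ is locally free and a Jordan--H\"older filtration of
$F$ induces a filtration of $\widetilde F$ by subbundles. Let $\eta$ be a K\"ahler form on
$Q$, and put $\omega_t=\omega+t\eta$, as in \cite{BS}. Each quotient of the filtration is
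stable for $\omega$. It is then stable for $\omega_t$ with small $t>0$, since the
$\omega$-slopes of its subsheaves are discrete and their degrees with respect to the
classes $\omega^j\eta^{m-1-j}$ are bounded above.

By \cite{UY} such a quotient has a Hermitian--Einstein metric for $\omega_t$. Its curvature
$F_t$ satisfies $iF_t\wedge\omega_t^{m-1}=a_t\omega_t^m$ with $a_t\to a$. By the
Chern--Weil formula, $F_t$ is bounded in $L^2(\omega_t)$. Therefore
\[
\int|F_t\wedge(\omega_t^{m-1}-\omega^{m-1})|
\le C\Big(\int|\omega_t^{m-1}-\omega^{m-1}|_{\omega_t}^2\,\omega_t^m\Big)^{1/2},
\]
which tends to 0 by dominated convergence. Fix a small $t$. Split the filtration smoothly,
and multiply the metrics on the quotients by constants so that the second fundamental forms
become small. This gives a smooth metric $h_1$ on $\widetilde F$ for which (\ref{L1}) is
small.

Let $h_0$ be the quotient of a fixed smooth metric on $P_F$. It is also a smooth metric on
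$\widetilde F$. Let $Z\subset\P_m$ be a subvariety of codimension $\ge2$ outside which
$\pi$ is an isomorphism and $F$ is locally free. Take a cutoff function $\chi$, equal to 1
near $Z$ and supported in its $\delta$-neighbourhood, with
$|\nabla\chi|^2+|\nabla^2\chi|\le C\delta^{-2}$. Put $h=\chi h_0+(1-\chi)h_1$. As $h_0$ and
$h_1$ are smooth on $Q$,
\[
|F_h|_\omega\le C(\tr_\omega\eta+\delta^{-2})
\]
on that neighbourhood. Its volume is $O(\delta^4)$, and $\tr_\omega\eta$ is integrable. So
(\ref{L1}) is still small for small $\delta$.

Finally, outside $Z$ split $P_F$ orthogonally into the kernel and a copy of $F$, and
replace the metric on the second summand by $h$. Nothing is changed near $Z$, so the new
metric is smooth on $\P_m$.
\end{proof}

\begin{sub}\label{neckest}{\bf Proposition}\ {\rm (Estimate across a neck)}.
Let $(P,d,\tau)$ be a neck of $M$ with $\tau(y_0)=0$, and let $\B$ be a small ball around
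$0\in\C^n$. Let $\omega_y$ be K\"ahler forms on $\overline\B$ which converge smoothly to
$\omega_{y_0}$ as $y\to y_0$, and let $c\ge0$. For every $\eps>0$ there are a constant $C$
and a neighbourhood of $y_0$ with the following property.

Let $y$ be a point of this neighbourhood with $\tau(y)\ne0$. Let $H$ be a metric on
$M|\{y\}\times\B$ such that $K_H\le c$ and $|e|_H\le1$ for the basis elements $e$ of $P_0$.
Then
\[
|e|_H\le C\,|\tau(y)|^{\lambda(e)-\eps}\qquad\text{for }|z|\le|\tau(y)| .
\]
\end{sub}

\begin{proof}
After a linear change of coordinates, $\omega_{y_0}$ is Euclidean at 0. Take $k$ and $h$
from Lemma \ref{barrier}, and modify $k$ inside the unit ball to a smooth metric $\tilde k$
on $\C^n$. Writing $\tau=\tau(y)$, put
\[
k_y(e,e')(z)=|\tau|^{\lambda(e)+\lambda(e')}\,\tilde k(e,e')(z/|\tau|).
\]
This metric equals $k$ for $|z|\ge|\tau|$. Let $h_y$ be its quotient metric on
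$M|\{y\}\times\B$, and let $\varphi_y\ge0$ be the least function with
$K_{h_y}\ge-\varphi_y$. Since $h_y$ is a quotient metric,
\begin{equation}\label{dom}
\varphi_y\le C(|z|+|\tau|)^{-2}.
\end{equation}
This bound holds up to the singular set of the sheaf. Here and below $C$ may depend on
$\eps$.

Rescale the annulus $\delta<|z|<2\delta$, where $\delta\ge|\tau|$, to $1<|z|<2$. The metric
$k_y$ becomes $k$, and the differential becomes $\sum\delta^wd_w(y)$. Let $y\to y_0$,
$\delta\to0$ and $|\tau|/\delta\to0$. The terms with $w>0$ tend to 0. So do those with
$w<0$, which are $O((|\tau|/\delta)^{|w|})$ by \ref{neck}(i). Thus the differential
converges uniformly to $d_0(y_0)$. Near a point where the cone is locally free, the ranks
of the differentials are then constant, and the quotient metrics converge smoothly to $h$.
By (\ref{dom}) and dominated convergence, there is a constant $A\ge2$ such that
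\begin{equation}\label{annuli}
\int_{\delta<|z|<2\delta}|z|^{2-2n}\varphi_y\le2\eps\qquad
\text{for }A|\tau|\le\delta\le A^{-1}
\end{equation}
and all $y$ near $y_0$.

The function $u=\log\tr(h_y^{-1}H)$ is the logarithm of the squared norm of the quotient
map $(P_0,k_y)\to(M,H)$. It is bounded above on $\B$, and near $\partial\B$ it is bounded
above independently of $y$. By (\ref{bochner}), $\Delta u\ge-c-\varphi_y$ outside an
analytic set. As $u$ is bounded above, this inequality holds on all of $\B$ in the sense of
distributions. The Green function of $(\B,\omega_y)$ is at most $C_0|x-z|^{2-2n}$, where
$C_0$ does not depend on $y$ or $\eps$. Hence
\[
u(x)\le C+C_0\int_\B|x-z|^{2-2n}\varphi_y(z).
\]
Let $|x|\le|\tau|$. By (\ref{dom}), the regions $|z|\le A|\tau|$ and $|z|\ge A^{-1}$
contribute at most $C$. The rest is covered by $O(\log(1/|\tau|))$ annuli as in
(\ref{annuli}), on which $|x-z|\ge|z|/2$. So
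\[
u(x)\le C+C_1\eps\log(1/|\tau|),
\]
with $C_1$ independent of $\eps$. Since
$|e|_H^2\le\exp(u)\,|e|^2_{k_y}\le C\exp(u)\,|\tau|^{2\lambda(e)}$ at $x$, the assertion
follows on renaming $\eps$.
\end{proof}

\begin{sub}\label{thmmetric}{\bf Theorem.}
Let $(X,\omega)$ be a K\"ahler manifold and $\kf$ a family of sheaves on $X\times S$. For
$s$ in some subset of $S$, let $H_s$ be a metric on $\kf_s$. Assume that, locally uniformly
on $X\times S$,
\begin{itemize}
\item[(a)] $K_{H_s}$ is bounded above;
\item[(b)] the norm of each local section of $\kf$ is bounded above;
\item[(c)] the norm of a local generator of $\det\kf$ is bounded away from zero.
\end{itemize}
Let $W$ be a chart of the bubble model, $\hat e_1,\dots,\hat e_r$ a frame of
$\widehat E_W$, and $\rho$ an equation of $D$ on $W$. Then for every $\eps>0$, on compact
subsets of $W$ and wherever the metric is defined,
\begin{equation}\label{norm}
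C_\eps^{-1}|\rho|^\eps\le\big(H(\hat e_i,\hat e_j)\big)\le C_\eps|\rho|^{-\eps}.
\end{equation}
If the $H_s$ are Hermitian--Einstein with bounded constants, then also
\begin{equation}\label{curv}
|F_{H_s}|\le C_\eps|\rho|^{-2-\eps}.
\end{equation}
\end{sub}

\begin{proof}
It suffices to prove the estimates near a given $y_0\in W$. Let $\tau_1,\dots,\tau_m$ be
the scales of the chain on $W$, so that we may take $\rho=\tau_1\cdots\tau_m$. A point $y$
lies over some $(x,s)$. Pull back $H_s$ and $|\tau_1\cdots\tau_i|^{-2}\omega$ under
$z\mapsto x+\tau_1\cdots\tau_iz$. We obtain metrics on the fibres of $M^{(i)}$, for which
$K_H$ is still bounded above, and K\"ahler forms which converge smoothly as $y\to y_0$.

We claim that generators of $M^{(i)}$ have norm at most
$C_\eps|\tau_1\cdots\tau_i|^{-\eps}$ on a fixed ball, for $y$ near $y_0$. The claim does not
depend on the choice of generators. For $i=0$ it is (b). A neck with $\tau_i(y_0)\ne0$
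changes nothing. To a neck with $\tau_i(y_0)=0$ we apply Proposition \ref{neckest}, after
dividing the metric by the bound already obtained. The new generators are
$\tau_i^{-\lambda(e)}e$, so the claim follows by induction.

Extend the frame to a basis of the free module $M^{(m)}$. The claim gives the upper bound
in (\ref{norm}), on a fixed ball. By (\ref{det}) and (c), the determinant of the matrix in
(\ref{norm}) is bounded below there. This gives the lower bound.

For (\ref{curv}) we work on this last ball, where $\kappa^{-1}\le H\le\kappa$ with
$\kappa=C_\eps|\rho|^{-\eps}$. Let $\alpha=H^{-1}\partial H$ be the connection form. The
Hermitian--Einstein equation and the Bianchi identity give the Bochner inequalities
\[
\Delta\tr H\ge\kappa^{-1}|\alpha|_H^2-C\kappa,\qquad
\Delta|\alpha|_H^2\ge-C|\alpha|_H^2 .
\]
Integrating the first against a cutoff function, we get $\int|\alpha|_H^2\le C\kappa^2$ on
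a smaller ball. The second then gives $|\alpha|_H\le C\kappa$ near the centre. Change the
frame by a constant matrix so that $H(0)=1$, and dilate by the factor $\kappa$. Now $H$,
$H^{-1}$ and the first derivatives of $H$ are bounded on a fixed ball, and elliptic
regularity bounds the curvature at the centre. Undoing both dilations, we obtain
$|F_{H_s}|\le C\kappa^2|\rho|^{-2}$.
\end{proof}

\begin{sub}\label{corBS}{\bf Corollary.}
Let $H$ be a Hermitian--Einstein metric on a reflexive sheaf $\kf$ over a K\"ahler
manifold, admissible in the sense that its curvature is locally square integrable. Then
(\ref{norm}) and (\ref{curv}) hold on the bubble model of $\kf$. A holomorphic section of
$E$ on $W\smallsetminus D$ extends to a section of $\widehat E_W$ if and only if its norm is
locally $O(|\rho|^{-\eps})$ for all $\eps>0$.
\end{sub}

\begin{proof}
By \cite[Theorem 2]{BS}, the local sections of a reflexive sheaf are bounded in an
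admissible Hermitian--Einstein metric. Applied to $\kf$ and to $(\det\kf)^*$, this gives
(b) and (c). For the last assertion, note that a function $g$ with the stated growth is
holomorphic on the normal space $W$, because $g^k\rho$ is locally bounded for all $k$.
\end{proof}

\section{The compactified moduli space}

In this section $X$ is projective, and $\omega$ represents a polarization $\ko_X(1)$.

\begin{sub}\label{stablefam}{\bf Proposition.}
Let $\kf$ be a family of stable sheaves on $X\times S$. Fix a continuous metric on
$\det\kf$ which is Hermitian--Einstein on the fibres. For those $s$ for which $\kf_s$ is
locally free, let $H_s$ be the Hermitian--Einstein metric with this determinant. Then
(\ref{norm}) and (\ref{curv}) hold.
\end{sub}

\begin{proof}
Only condition (b) of Theorem \ref{thmmetric} needs a proof. The argument is the usual one
for comparing Uhlenbeck limits with flat limits, see \cite{GSTW}. Locally on $S$ there is a
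surjection $q:\ko_X(-l)^{\oplus p}\to\kf$. Put $m_s=\sup_X|q_s|$. Since
$\Delta|q_s|^2\ge-C|q_s|^2$, we have $m_s\le C\|q_s\|_{L^2}$.

Suppose that $s_i\to s_0$ and $m_{s_i}\to\infty$. By Uhlenbeck compactness \cite{Na,Ti}, a
subsequence of the connections converges smoothly modulo gauge outside a closed set of
finite $(2n-4)$-dimensional measure. By \cite{BS} the limit defines a polystable reflexive
sheaf $E_\infty$ of the same rank and slope. We may assume that $q_{s_i}/m_{s_i}$ converges
to a holomorphic map $q_\infty$, which is nonzero by the $L^2$ bound. By flatness, local
sections of $\ker q_{s_0}$ extend to sections of $\ker q$. So $q_\infty$ factors through a
nonzero map $\kf_{s_0}\to E_\infty$, and this map is injective by stability. Hence
$\bigwedge^rq_\infty\ne0$. But $\bigwedge^rq_s$ is bounded by our normalization, so that
$\bigwedge^r(q_{s_i}/m_{s_i})\to0$. This contradiction proves (b).
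\end{proof}

\begin{sub}\label{constr}{\bf The construction.}\rm\
Fix Chern classes for which the rank and the degree are coprime. The Gieseker--Maruyama
space is then projective, all its points are stable sheaves, and it has a universal family
\cite[Theorem 4.6.5]{HL}. Let $\overline\km$ be the normalization of the reduced closure of
the locus of vector bundles, and let $\km\subset\overline\km$ be the open set of vector
bundles.

The bubble model $Y\to X\times\overline\km$ of the universal family is projective, and its
fibres over $\km$ are copies of $X$. They define a morphism from $\km$ to the Chow variety
of $Y$. Let $\widehat\km$ be the closure of its graph in $\overline\km\times\Chow(Y)$.

Call a family of stable sheaves over a normal variety $S$ a {\em bubble family} if all
fibres of its bubble model over $S$ have dimension $n$. The model is then a family of
$n$-dimensional spaces over $X$, carrying an orbibundle. Every family over a smooth curve is
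a bubble family.
\end{sub}

\begin{sub}\label{thmcomp}{\bf Theorem.}
The variety $\widehat\km$ is a projective compactification of $\km$ with a birational
morphism to $\overline\km$.
\begin{itemize}
\item[(i)] Let $S^\circ$ be a dense open subset of a normal variety $S$. A morphism
$S^\circ\to\km$ extends to $S\to\widehat\km$ if and only if it extends to a morphism
$S\to\overline\km$ which induces a bubble family.
\item[(ii)] In particular, the normalization of $\widehat\km$ carries a bubble family. The
universal vector bundle extends to an orbibundle on its model, and the Hermitian--Einstein
metrics, normalized as in \ref{stablefam}, satisfy (\ref{norm}) and (\ref{curv}) on the
whole of this model.
\end{itemize}
\end{sub}

\begin{proof}
Given an extension $S\to\overline\km$, let $Z$ be the closure of $X\times S^\circ$ in
$Y\times_{\overline\km}S$. By Theorem \ref{thmmodel}(ii), the bubble model over $S$ is the
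normalization of $Z$. An equidimensional family of cycles over a normal complex variety
defines a morphism to the Chow variety \cite[I.3]{Ko}. So a bubble family gives a morphism
to $\widehat\km$. Conversely, given such a morphism, $Z$ lies in the support of the induced
family of $n$-cycles, and its fibres have dimension $n$. This proves (i). Part (ii) follows
from (i), Theorem \ref{thmmodel} and Proposition \ref{stablefam}.
\end{proof}

\section{Bubble models of some sheaves of rank 2}

\begin{sub}\label{ex1}{\bf Example.}\rm\
The degeneration with $c_2=2$ on $\P_2$ in \cite[Example 8.3]{MTT} is given near its
singular point by the relation matrix
\[
\begin{pmatrix}x_1&x_2&\alpha_1t&\alpha_2t\\ \beta_1t&\beta_2t&x_1&x_2\end{pmatrix},
\]
with general constants $\alpha_i,\beta_i$. The tangent cone is the sum of two copies of the
maximal ideal. The generators have degree 1 and the relations have degree 2, so $\fg^0=0$.
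The functions $c_j$ span the same space as $x_1,x_2,t$, and all $w_j$ are 1. The bubble is
locally free. Thus $Y$ is the ordinary blowup of the point, and $\widehat E$ is the limit
bundle found in \cite{MTT}.
\end{sub}

\begin{sub}\label{ex2}{\bf Two necks on a threefold.}\rm\
Near the origin of $\C^3\times\C$, let $\kf$ have the generators $e_1,e_2,e_3$ and the
relation
\[
x_1e_1+x_2e_2+p(x_3,t)\,e_3,\qquad p(x_3,0)=O(x_3^2).
\]
Write $p'=\partial p/\partial x_3$. The family of germs has the relation
\[
(x_1+z_1)e_1+(x_2+z_2)e_2+(p+p'z_3+\cdots)e_3 .
\]
At the origin we give the generators the degrees $1,1,0$ and the relation the degree 2.
The resulting graded module is an extension of the ideal $(z_1,z_2)$ by $Re_3$. It is a
cone with $\Theta=1$. The space $[d_0,\fg^0]$ is spanned by $z_1e_3$ and $z_2e_3$. So the
functions $c_j$ are $x_1,x_2,p',p$, with $w_j=1,1,1,2$, and the first scale satisfies
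\[
|\tau_1|\asymp|x_1|+|x_2|+|p'|+|p|^{1/2}.
\]

The rescaled module is free unless $x_1/\tau_1$, $x_2/\tau_1$ and $p/\tau_1^2$ all vanish.
At such a point $p'/\tau_1\ne0$, and the tangent cone is given by the Euler sequence on
$\P_2$. Its generators have degree $\frac12$, its relation has degree $\frac32$, and
$\Theta=\frac34$. The second scale satisfies
\[
|\tau_2|\asymp\frac{|x_1|+|x_2|}{|\tau_1|}+\frac{|p|}{|\tau_1|^2},
\]
and after it the module is free.

Consequently, every family of metrics as in Theorem \ref{thmmetric} agrees, up to factors
$C_\eps|\tau_1\tau_2|^{-\eps}$, with the quotient of the metric in which $e_1,e_2,e_3$ are
orthogonal and
\[
|e_1|=|e_2|=|\tau_1|\,|\tau_2|^{1/2},\qquad |e_3|=|\tau_2|^{1/2}.
\]
\end{sub}

\begin{sub}\label{ex3}{\bf Special cases.}\rm\
For $p=t$ there is one neck, and we recover an instanton of size $|t|^{1/2}$ shrinking to a
line. For $p=tx_3$ both necks occur. Along $x_1=x_2=0$ one finds
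$|\rho|\asymp|tx_3|^{1/2}$ for $|x_3|\ge|t|$, and $|\rho|\asymp|x_3|$ for $|x_3|\le|t|$. So
the instanton along the line passes into a point singularity at the scale $|t|$, as in the
example of \cite{Li}.

For $p=x_3^k$, $k\ge2$, we have a single reflexive sheaf with an isolated singularity. The
model is the blowup of $\C^3$ with weights $(k,k,2)$. Every admissible Hermitian--Einstein
metric on this sheaf satisfies
\[
|F_H|\le C_\eps\big(|x_1|^2+|x_2|^2+|x_3|^k\big)^{-1-\eps}.
\]
For $k=2$ the cone comes from a bundle on $\P_2$ with Jordan--H\"older quotients
$\ko_{\P_2}$ and the ideal sheaf of a point. By \cite{CS3}, the rescaled connections then
bubble along a line. Hence $|F_H|$ is not $O(|x|^{-2})$, and Theorem \ref{thmmetric} does
not hold with $\eps=0$.
\end{sub}

\end{document}
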